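\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{satz}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
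\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The Mordell--Lang conjecture for commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Mordell--Lang theorem for every connected commutative algebraic group $G$ over $\Qb$. If a subgroup $\Gamma$ of finite rank is Zariski dense in an irreducible subvariety $X$, then either $X$ is a coset, or $\Gamma$ acquires a non-zero unipotent element modulo the stabilizer of $X$. This is a common generalization of the theorems of Faltings, Vojta and McQuillan on semiabelian varieties, of Hindry on torsion points, and of Laurent on polynomial-exponential equations. The proof rests on a linear height inequality, which we obtain by degenerating $G$ to a split extension. As applications, we treat universal vector extensions of abelian varieties and equations with polynomial coefficients on semiabelian varieties.
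\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this article we extend the Mordell--Lang theorem from semiabelian varieties to all commutative algebraic groups over $\Qb$. The literal extension is false, since a parabola in $\G_a^2$ contains infinitely many points of $\Z^2$. We show that every failure is caused by a unipotent element.

\begin{satz}[Theorem \ref{thm_main}]
Let $G$ be a connected commutative algebraic group over $\Qb$ and let $\Gamma\subset G(\Qb)$ be a subgroup of finite rank. Let $X\subset G$ be an irreducible subvariety with stabilizer $H$ such that $X\cap\Gamma$ is Zariski dense in $X$. Then $X$ is a translate of $H$, or the image of $\Gamma$ in $G/H$ contains a non-zero unipotent element.
\end{satz}

We first review the known cases. Write $V$ for the maximal unipotent subgroup of $G$ and $\pi\colon G\to S=G/V$ for the semiabelian quotient. For $V=0$ the statement is Lang's conjecture \cite{Lang}, proved in \cite{Fal91,Fal94,Voj,McQ}.

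\begin{satz}[Faltings, Vojta, McQuillan]
An irreducible subvariety of a semiabelian variety in which a subgroup of finite rank is Zariski dense is a translate of an algebraic subgroup.
\end{satz}

For $V\neq0$, Hindry \cite{Hin} settled the case of a torsion group $\Gamma$. If $G$ is linear and $\Gamma$ is finitely generated, then $X\cap\Gamma$ is defined by polynomial-exponential equations, and the statement is essentially Laurent's theorem \cite{Lau84,Lau89}. Cyclic groups $\Gamma$ are accessible by Skolem's $p$-adic method. Ghioca, Hu, Scanlon and Zannier \cite{GHSZ} took up the problem for the product of $\G_a$ with an abelian variety and obtained partial and conditional results. To our knowledge, there was no general theorem for groups with both an additive and an abelian part, such as universal vector extensions or generalized Jacobians with non-reduced modulus.

Our proof goes through a height inequality. Let $h$ be an ample height on $G$, and let $h_V$ be the height attached to the divisor at infinity of the affine bundle $\pi$. The \emph{special locus} $\Sp(X)$ is the union of all translates $x+H\subset X$ of connected algebraic subgroups $H\not\subset V$.

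\begin{satz}[Theorem \ref{thm_height}]
Let $X\subset G$ be a subvariety and let $\Lambda\subset S(\Qb)$ be a subgroup of finite rank. There is a constant $C$ such that
\[
h(x)\le C\,(1+h_V(x))
\]
for all $x\in X\setminus\Sp(X)$ with $\pi(x)\in\Lambda$.
\end{satz}

The inequality also gives information when $\Gamma$ contains unipotent elements. If $\Gamma$ is finitely generated, the points of $\Gamma$ on $X\setminus\Sp(X)$ lie at logarithmic distance from $\Gamma\cap V$ (Theorem \ref{thm_finite}). For linear groups an estimate of this shape is due to Laurent, and it cannot be improved in general (Example \ref{ex_log}). We do not go beyond this estimate when $\Gamma\cap V\ne0$, a case which is also allowed in \cite{GHSZ}.

We use Vojta's method, in the axiomatic form given to it by R\'emond \cite{Rem05}. The additive part raises two problems.
\begin{enumerate}[(i)]
\item The method needs a positive intersection number, which in the semiabelian case comes from a generically finite morphism. If $G\to S$ does not split, the divisor at infinity need not move, and there is no morphism to $V$ to work with.
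\item The height $h_V$ is neither linear nor quadratic, and we have to show that it is negligible on $X\cap\Gamma$.
\end{enumerate}

For (i), we multiply the class of the extension by a parameter $\tau$ and let $\tau$ tend to $0$. A subvariety of $G$ then specializes to subvarieties of $S\times V$, where the divisor at infinity does move. The danger is that these limits have larger stabilizers than the original subvariety. The main geometric result (Proposition \ref{prop_limit}) says that, unless the subvariety is special, no non-zero connected subgroup of $S$ stabilizes all of its limits.

For (ii), the local heights at infinity satisfy an approximate ultrametric inequality, so $h_V$ grows logarithmically on a finitely generated group (Lemma \ref{lem_log}). A uniform version of Hindry's theorem reduces groups of finite rank to this case.

\subsection{Outline}
Section \ref{sec_heights} sets up heights on commutative groups and states R\'emond's inequality. Section \ref{sec_main} contains the proofs of the main theorems. There we study the special locus and the limits of a subvariety, bound the intersection numbers from below, and deduce a Vojta inequality on $G$ (Proposition \ref{prop_vojta}). Section \ref{sec_ex} gives applications and examples. Appendix \ref{app} proves a homogeneity property of intersection numbers, due to Vojta, in the form in which we use it.

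\subsection{Notation and conventions}
Varieties are defined over $k=\Qb$ and identified with their sets of $k$-points. Subvarieties are closed and reduced. Line bundles are written additively, and obvious pullbacks are omitted.
\begin{itemize}
\item $G$ is a connected commutative algebraic group. Its maximal connected affine subgroup is $V\times T$, where $V$ is a vector group and $T=\G_m^t$. We put $S=G/V$ and $A=S/T$, and we also regard $T$ as a subgroup of $S$.
\item An element of $G$ is \emph{unipotent} if it lies in $V$. The unipotent elements of a quotient $G/H$ form the image of $V$, because $G/(H+V)$ is semiabelian.
\item A group $\Gamma$ has \emph{finite rank} if $\Gamma\otimes\Q$ has finite dimension. If $\Gamma$ is finitely generated, $\|\gamma\|$ is the word length for a fixed finite set of generators.
\item $\sum_v$ denotes the sum over the places of a sufficiently large number field $K$, with weights $[K_v:\Q_v]/[K:\Q]$. A \emph{bounded family} $(c_v)$ consists of constants $c_v\geq0$ which depend only on the place of $\Q$ below $v$ and vanish for almost all of these.
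\item $h_\PP$ is the absolute logarithmic Weil height on projective space.
\end{itemize}

\section{Heights and R\'emond's inequality}\label{sec_heights}

\subsection{Heights on commutative groups}
We use Serre's compactification \cite{Ser} and the canonical heights of \cite[\S2]{Voj}.

\begin{construction}\label{constr_comp}
Let $\ol V$ be the space of lines in $V\oplus k$, on which $u\in V$ acts by $(w,c)\mapsto(w+cu,c)$. Put
\[
\ol S=S\times^T(\PP^1)^t,\qquad \ol G=G\times^{V\times T}\big(\ol V\times(\PP^1)^t\big).
\]
These are smooth projective varieties with an action of $G$, and $\ol G\to\ol S$ is a $\ol V$-bundle. Let $E_j^0,E_j^\infty\subset\ol S$ be the divisors on which the $j$-th toric coordinate is $0$, respectively $\infty$. Put $M=\sum_j(E_j^0+E_j^\infty)$, and let $D\subset\ol G$ be the hyperplane at infinity.

The difference $E_j^0-E_j^\infty$ is the pullback of an algebraically trivial line bundle on $A$. Thus $E_j^0$ and $E_j^\infty$ are disjoint and numerically equivalent, and hence nef. We have $D=\ol S\times\PP(V)$, and $\cl O(D)|_D$ is the pullback of $\cl O(1)$, so $D$ is nef. Fix a symmetric, very ample and projectively normal line bundle $L$ on $A$. Since $M$ and $M+D$ are nef and relatively ample over $A$, the classes $L+M$ and $L+M+D$ are ample on $\ol S$ and $\ol G$, respectively.

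The N\'eron metrics on algebraically trivial line bundles give homomorphisms $\ell_{j,v}\colon S(k)\to\R$ whose positive and negative parts are local heights for $E_j^0$ and $E_j^\infty$. For $s\in S$ with image $\bar s\in A$, set
\[
|s|_A=\hat h_L(\bar s)^{1/2},\qquad |s|_T=\sum_v\sum_j|\ell_{j,v}(s)|.
\]
Both are seminorms on $S(k)\otimes\Q$, and we pull them back to $G$. Let $h_V\geq0$ be a height on $G$ attached to $D$. Then
\[
h(x)=|x|_A^2+|x|_T+h_V(x)
\]
is a height for the ample class $L+M+D$.
\end{construction}

\begin{lemma}\label{lem_log}
Let $\Gamma\subset G$ be finitely generated. There is a constant $C$ such that $h_V(\gamma)\le C\log(2+\|\gamma\|)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The divisor $D$ is pulled back from the compactification of $G/T$, so we may assume that $T=0$. Consider the vector bundle $\cl E=G\times^V(V\oplus k)$ on $A$. Its bundle of lines is $\ol G$, and $G$ is the locus in $\cl E$ where the last coordinate is $1$. If $(N_v)$ is an adelic metric on $\cl E$, then $\lambda_v(x)=\log^+N_v(x)$ is a local height for $D$.

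The addition of $G$ is the restriction of the map
\[
\big((g,(w,c)),\,(g',(w',c))\big)\longmapsto\big(g+g',(w+w',c)\big).
\]
This is a linear map between vector bundles on the projective variety $A\times A$. Hence there is a bounded family $(c_v)$ with
\begin{equation}\label{eq_ultra}
\lambda_v(x+y)\le\max\{\lambda_v(x),\lambda_v(y)\}+c_v .
\end{equation}
Let $\gamma_1,\dots,\gamma_l$ be the generators of $\Gamma$, their negatives and $0$. If $\gamma$ is a sum of $2^n$ of these, induction on $n$ gives $\lambda_v(\gamma)\le\max_i\lambda_v(\gamma_i)+nc_v$. Now sum over $v$.
\end{proof}

\begin{remark}
Inequality \eqref{eq_ultra} is a coarse form, valid at all places, of the following non-archimedean fact: a lattice in a vector extension lies in an open subgroup which is bounded in the vector direction. For universal extensions of $1$-motives, such subgroups are constructed in \cite[\S3.3]{Sef}.
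\end{remark}

\subsection{The generalized Vojta inequality}
Let $\ol X$ be an irreducible projective variety of positive dimension. Let $\cl L$ be a line bundle on $\ol X$, with a finite family $W$ of sections defining a closed immersion. Fix integers $m\geq2$ and $\kappa,N\geq1$, and a real number $\eta\geq1$. For a tuple $a=(a_1,\dots,a_m)$ of positive integers, put $|a|=\sum a_i$ and $\cl N_a=\sum a_i\,\mathrm{pr}_i^*\cl L$ on $\ol X^m$. A \emph{datum of weight $a$} consists of the following.
\begin{enumerate}
\item A morphism $\beta\colon\cl X\to\ol X^m$ from an irreducible projective variety, which is an isomorphism over a dense open set $U$.
\item A nef line bundle $\cl M$ and a line bundle $\cl P$ on $\cl X$, with injections of $\cl P$ and of $\cl P-\cl M$ into $\kappa\beta^*\cl N_a$ which are isomorphisms over $U$.
\item A family $\Xi$ of sections of $\cl P$ defining a closed immersion, whose images are monomials of multidegree $\kappa a$ in the $m$ copies of $W$.
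\item A generating family $\Theta$ of at most $N$ sections of $\cl P-\cl M$, whose images are polynomials of multidegree $\kappa a$ in the copies of $W$. The family of all coefficients of these polynomials has height at most $\eta|a|$.
\end{enumerate}

\begin{theorem}[R\'emond]\label{thm_remond}
There is a constant $c$, depending only on $\ol X,\cl L,W,m,\kappa,N,\eta$, with the following property. Take a datum of weight $a$ and a point $x\in U$. Suppose that for every product $Y=Y_1\times\dots\times Y_m$ of irreducible subvarieties of $\ol X$ with $x\in Y$, the strict transform $\wt Y\subset\cl X$ satisfies
\[
\cl M^{\dim Y}\cdot\wt Y\ \geq\ \prod_i a_i^{\dim Y_i}.
\]
If $a_i\geq c\,a_{i+1}$ for $i<m$ and $h_\PP(W(x_i))\geq c$ for all $i$, then
\[
\sum_i a_i\,h_\PP(W(x_i))\le c\,\big(h_\PP(\Xi(x))-h_\PP(\Theta(x))\big).
\]
\end{theorem}

This is the main theorem of \cite{Rem05}, in the case $t_1=t_2=\kappa$, $\theta=1$, $\omega=0$ of its parameters. See also \cite{Dill}.

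\section{The Mordell--Lang theorem for commutative groups}\label{sec_main}
This section is devoted to the following three theorems.

\begin{theorem}\label{thm_main}
Let $\Gamma\subset G$ be a subgroup of finite rank. Let $X\subset G$ be an irreducible subvariety with stabilizer $H$ such that $X\cap\Gamma$ is Zariski dense in $X$. Then $X$ is a translate of $H$, or the image of $\Gamma$ in $G/H$ contains a non-zero unipotent element.
\end{theorem}

\begin{theorem}\label{thm_height}
Let $X\subset G$ be a subvariety and let $\Lambda\subset S$ be a subgroup of finite rank. There is a constant $C$ such that $h(x)\le C(1+h_V(x))$ for all $x\in X\setminus\Sp(X)$ with $\pi(x)\in\Lambda$.
\end{theorem}

\begin{theorem}\label{thm_finite}
Let $X\subset G$ be a subvariety and let $\Gamma\subset G$ be a subgroup.
\begin{enumerate}[(a)]
\item If $\Gamma$ is finitely generated, there is a constant $C$ such that every $\gamma\in\Gamma\cap(X\setminus\Sp(X))$ satisfies
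\[
\min_{u\in\Gamma\cap V}\|\gamma-u\|\le C\log(2+\|\gamma\|).
\]
\item If $\Gamma$ has finite rank and $\Gamma\cap V=0$, then $\Gamma\cap(X\setminus\Sp(X))$ is finite.
\end{enumerate}
\end{theorem}

As always with Vojta's method, the constants are not effective.

\subsection{The special locus}
Hindry's theorem \cite{Hin} says that the Zariski closure of a set of torsion points in a commutative algebraic group over $k$ is a finite union of translates of connected algebraic subgroups. We need it uniformly for the translates of $X$. The deduction is an instance of the automatic uniformity of Hrushovski and Scanlon, see \cite{Sca}.

\begin{prop}\label{prop_MM}
Let $X\subset G$ be a subvariety. There are an integer $N$ and a finite set $\cl H$ of connected algebraic subgroups of $G$, each with Zariski dense torsion, with the following property. For every $x\in G$, the closure of $(X-x)\cap G_\tors$ is a union of at most $N$ translates of members of $\cl H$.
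\end{prop}

\begin{proof}
Fix a projective embedding of $\ol G$. Translation preserves degrees, so all translates of $X$ are cut out in $G$ by forms of one fixed degree. These forms make up a space of finite dimension $n$. Therefore every intersection of translates of $X$ is an intersection of $n$ of them.

For $y=(y_1,\dots,y_n)\in G^n$ put $X_y=\bigcap_i(X-y_i)$. The set
\[
\Omega=\{(y,z)\in G^n\times G : X_y+z\subset X\}
\]
is constructible. Let $E=(X-x)\cap G_\tors$ be non-empty, and choose $y\in E^n$ with $X_y=\bigcap_{z\in E}(X-z)$. Then $E$ lies in the fiber $\Omega_y$. Since $x\in X_y$, we also have $\Omega_y\subset X-x$. Thus $E=\Omega_y\cap G_\tors$.

Write $\Omega$ as a finite union of locally closed sets $\Omega'$. For each $\Omega'$, let $C$ run through the irreducible components of the closure of the set of torsion points of $\Omega'$. Then $C\cap\Omega'$ is open in $C$, and $E$ is the union of the sets $(C\cap\Omega')_y\cap G_\tors$. By Hindry's theorem, $C$ is a translate of a subgroup of $G^{n+1}$. So the non-empty fibers $C_y$ are translates of a subgroup $H_C\subset G$ which does not depend on $y$.

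Let $H'_C$ be the closure of the torsion of $H_C$. If $C_y$ contains a torsion point $z_0$, its torsion points form a dense subset of $z_0+H'_C$. Hence the closure of $(C\cap\Omega')_y\cap G_\tors$ is a union of connected components of $z_0+H'_C$. We take for $\cl H$ the identity components of the groups $H'_C$.
\end{proof}

\begin{cor}\label{cor_special}
Let $X\subset G$ be a subvariety and let $N$ be as above.
\begin{enumerate}[(a)]
\item The set $\Sp(X)$ is closed. If $X$ is irreducible and $\Sp(X)=X$, then $X$ is stable under a connected subgroup not contained in $V$.
\item Suppose that $G$ and $X$ are defined over a number field $K$. If $x\in X\setminus\Sp(X)$ has a positive multiple in $G(K)$, then $[K(x):K]\le N$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $x+H\subset X$, with $H$ connected and $H\not\subset V$. Then $H$ has infinite torsion. So the closure of $(X-x)\cap G_\tors$ has a component of positive dimension through $0$, and this component is a member of $\cl H$. Non-zero members of $\cl H$ are not contained in $V$. It follows that
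\[
\Sp(X)=\bigcup_{0\neq H'\in\cl H}\{x: x+H'\subset X\},
\]
which proves (a).

For (b), let $\sigma\in\mathrm{Gal}(k/K)$. Then $\sigma x-x\in(X-x)\cap G_\tors$. The special locus is Galois stable, so $\sigma x\notin\Sp(X)$. Hence $\sigma x-x$ is an isolated point of the closure of $(X-x)\cap G_\tors$, and there are at most $N$ such points.
\end{proof}

\subsection{Limits of subvarieties}

\begin{construction}\label{constr_limit}
Let $\cl G$ be the quotient of $G\times V\times\A^1$ by the action $u\cdot(g,w,\tau)=(g+u,w-\tau u,\tau)$ of $V$. It is a smooth group scheme over $\A^1$. Its fiber $G_\tau$ is the pushout of $G$ along the multiplication by $\tau$ on $V$, and $G_0=S\times V$. The map $\iota_\tau\colon G\to G_\tau$, $g\mapsto(g,0,\tau)$, is an isomorphism for $\tau\neq0$. A local section of $\pi$ trivializes both $G$ and $\cl G$, and in these coordinates
\begin{equation}\label{eq_iota}
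\iota_\tau(s,w)=(s,\tau w).
\end{equation}
Construction \ref{constr_comp} works in this family. It gives a projective bundle $\ol{\cl G}$ over $\ol S\times\A^1$, with a relative divisor at infinity and an action of $T$.

Let $Y\subset G$ be an irreducible subvariety, let $e\geq1$, and let $\chi\colon\G_m\to T$ be a cocharacter. Let $\cl Y^{e,\chi}$ be the closure of
\[
\big\{(\chi(u)\cdot\iota_{u^e}(y),\,u): y\in Y,\ u\ne0\big\}
\]
in the base change of $\cl G$ along $\tau=u^e$. It is flat over the $u$-line, so its fiber at $u=0$ is empty or of pure dimension $\dim Y$. A \emph{limit} of $Y$ is an irreducible component of such a fiber. It is a subvariety of $S\times V$.

Limits exist, since the special fiber of $\cl Y^{1,0}$ contains $\pi(Y)\times0$. Replacing $(e,\chi)$ by $(ne,n\chi)$ is a base change and gives the same limits.
\end{construction}

We let $S$ act on $S\times V$ by translation in the first factor.

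\begin{prop}\label{prop_limit}
Let $Y\subset G$ be an irreducible subvariety with $\Sp(Y)\neq Y$, and let $H\subset S$ be a non-zero connected algebraic subgroup. Then some limit of $Y$ is not stable under $H$.
\end{prop}

\begin{proof}
We may replace $H$ by a non-zero connected subgroup. So we may assume that $H\cong\G_m$ or that $H$ is an abelian variety.

\textbf{Case 1: $H\cong\G_m$.} Then $H\subset T$ acts on $G$ and on $\cl G$. As $\Sp(Y)\ne Y$, the variety $Y$ is not stable under $H$. Hence it is generically finite over the closure $Y'$ of its image in $G/H$.

Let $Y'_0$ be a limit of $Y'$ for $(e,\chi)=(1,0)$. Choose a discrete valuation of $k(Y')(\tau)$ centered at the generic point of $Y_0'$, and extend it to a valuation $\nu$ of $k(Y)(\tau)$. Trivialize the $H$-torsor $\cl G\to\cl G/H$ near this center, and let $z$ be the fiber coordinate. Choose integers $n$ and $e\geq1$ with $e\,\nu(z)+n\,\nu(\tau)=0$. Put $\chi(u)=u^n\in H$, and extend $\nu$ to $k(Y)(u)$, where $u^e=\tau$.

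Now $u^nz$ is a unit for $\nu$. Therefore $\nu$ has a center on the special fiber of $\cl Y^{e,\chi}$, and this center maps to the generic point of $Y'_0$. Its closure $Y_0$ has dimension at least $\dim Y'_0=\dim Y$, so it is a limit of $Y$. It is generically finite over $Y_0'$, and hence it is not stable under $H$.

\textbf{Case 2: $H$ is an abelian variety.} Let $Y^0$ be the whole special fiber of $\cl Y^{1,0}$. We assume that $Y^0$ is stable under $H$, and we show that a general point of $Y$ lies in $\Sp(Y)$. By Corollary \ref{cor_special}(a), this contradicts the hypothesis.

\textbf{Step 1.} We describe $Y^0$. Let $Z$ be the closure of $\pi(Y)$ and put $d=\dim Y-\dim Z$. We have $Z\times0\subset Y^0\subset Z\times V$, so $Z$ is stable under $H$. The maps $(g,w,\tau)\mapsto(g,cw,c\tau)$, for $c\in k^\times$, preserve $\cl Y^{1,0}$. So the fibers $Y^0_s\subset V$ are cones.

Suppose that the closure of $Y$ in $\ol G$ contains a point $(s,[w])\in S\times\PP(V)$ of $D$. Approach it along a formal arc $(s(u),u^{-n}w(u))$ in $Y$, where $n\geq1$ and $w(0)$ is a non-zero multiple of $w$. Taking $\tau=u^n$ in \eqref{eq_iota} shows that $w\in Y^0_s$.

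\textbf{Step 2.} We construct a finite projection. For general $y\in Y$, the cone $C=Y^0_{\pi(y)}$ has dimension at most $d$. It is also the fiber of $Y^0$ over every point of $\pi(y)+H$. Choose a linear subspace $V'\subset V$ of codimension $d$ with $V'\cap C=0$. Put $G_H=\pi^{-1}(H)$ and $Q=G_H/V'$.

Let $Y_1$ be an irreducible component through $y$ of $Y\cap(y+G_H)$. This intersection is a fiber of $Y\to Z/H$, so
\[
\dim Y_1\geq d+\dim H=\dim Q .
\]
The closure $\ol Y_1\subset\ol G$ lies over the complete variety $\pi(y)+H\subset S$. By Step 1 it does not meet $S\times\PP(V')$. Thus the fiberwise linear projection from $\PP(V')$ is a morphism on $\ol Y_1$, and the preimage of $G/V'$ under it is $Y_1$. Hence $Y_1\to G/V'$ is proper. It is also affine, and therefore finite. Consequently $Y_2=Y_1-y\subset G_H$ is finite and surjective over $Q$.

\textbf{Step 3.} We find a subgroup stabilizing $Y_2$. Since $Q$ is normal, the normalized trace along $Y_2\to Q$ defines a section of the $V'$-torsor $G_H\to Q$. So $G_H\cong Q\times V'$ as a variety. Each linear coordinate of $V'$, restricted to $Y_2$, has a monic minimal polynomial over $k(Q)$, whose coefficients lie in $\cl O(Q)$. These polynomials are regular functions on $G_H$. Their common zero set $Y_3$ is finite over $Q$, so $Y_2$ is an irreducible component of $Y_3$.

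Let $G_H^{\mathrm{ant}}$ be the kernel of $G_H\to\operatorname{Spec}\cl O(G_H)$. It is connected, it has only constant regular functions, and the quotient by it is affine, see \cite{Bri}. It follows that $G_H^{\mathrm{ant}}$ stabilizes $Y_3$, and hence $Y_2$. It is not contained in $V$, because $G_H$ is not affine. Thus $y+G_H^{\mathrm{ant}}\subset Y$ and $y\in\Sp(Y)$.
\end{proof}

\subsection{Intersection numbers}
From now on we fix $m=\max(2,\dim S)$. We write
\[
\delta\colon S^m\to S^{m-1},\qquad (s_i)_i\mapsto(s_i-s_{i+1})_i
\]
for the difference map used by Faltings.

\begin{construction}\label{constr_bundle}
Let $b=(b_1,\dots,b_m)$ be positive integers and put $a_i=b_i^2$. An index $i$ on a divisor denotes the pullback from the $i$-th factor. For $1\le i<m$ and $1\le j\le t$, define divisors on $\ol S^m$ by
\[
U_{ij}=a_iE^0_{j,i}+a_{i+1}E^\infty_{j,i+1},\qquad U'_{ij}=a_iE^\infty_{j,i}+a_{i+1}E^0_{j,i+1}.
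\]
Let $\cl I_{ij}=\cl O(-U_{ij})+\cl O(-U'_{ij})$, and let $\wt S_b\to\ol S^m$ be the blow-up of $\cl I_b=\prod_{i,j}\cl I_{ij}$. It is $T^m$-equivariant and an isomorphism over $S^m$. On $\wt S_b$, the ideal $\cl I_{ij}$ defines a Cartier divisor $R_{ij}$. Let $d_i^\pm\colon A^m\to A$ be the map $x\mapsto b_ix_i\pm b_{i+1}x_{i+1}$. Following \cite{Voj,Rem03}, we set
\[
F_b=\sum_i(d_i^-)^*L+\sum_{i,j}(U_{ij}+U'_{ij}-2R_{ij}).
\]
The divisors $U_{ij}-R_{ij}$ and $U'_{ij}-R_{ij}$ are effective, disjoint and numerically equivalent. So $F_b$ is nef. On $\wt G_b=\wt S_b\times_{\ol S^m}\ol G^m$ we obtain the nef line bundle
\[
\cl M_b=F_b+\sum_i a_iD_i .
\]
For a subvariety of $S^m$ or $G^m$, a tilde denotes its closure in $\wt S_b$ or $\wt G_b$.
\end{construction}

\begin{prop}\label{prop_int}
Let $Y_1,\dots,Y_m\subset G$ be irreducible subvarieties with $\Sp(Y_i)\neq Y_i$. Put $Y=\prod Y_i$ and $n=\dim Y$. Then
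\[
\cl M_b^{\,n}\cdot\wt Y\geq\prod_i a_i^{\dim Y_i}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} We choose limits $Y_{i,0}$ of $Y_i$ such that the morphism
\[
\Psi=\delta\times\mathrm{id}\colon\ Y_0=\prod_iY_{i,0}\longrightarrow S^{m-1}\times V^m
\]
is generically finite. For a smooth point $p_i\in Y_{i,0}$, let $N_i\subset\Lie S$ be the intersection of the tangent space at $p_i$ with $\Lie S\times0$. The kernel of $d\Psi$ at $(p_i)_i$ is isomorphic to $\bigcap_iN_i$.

We choose the pairs $(Y_{i,0},p_i)$ one after the other. If the subspace $\bigcap_{l<i}N_l$ of $\Lie S$ is zero, any choice will do. Otherwise pick $\xi\ne0$ in it, and let $H\subset S$ be the smallest algebraic subgroup with $\xi\in\Lie H$. By Proposition \ref{prop_limit} there is a limit $Y_{i,0}$ which is not stable under $H$. An invariant vector field which is tangent to a subvariety at all smooth points lies in the Lie algebra of its stabilizer. So we can choose $p_i$ with $\xi\notin N_i$. As $m\geq\dim S$, we end with $\bigcap_iN_i=0$.

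\textbf{Step 2.} We specialize. We may assume that the chosen limits come from pairs $(e,\chi_i)$ with the same $e$. The fiber product of the families $\cl Y_i^{e,\chi_i}$ over the $u$-line is flat, and $Y_0$ is a component of its special fiber. Take its closure in the projective family whose fiber at $u$ is $\wt S_b\times_{\ol S^m}(\ol{G}_{u^e})^m$.

This closure is flat over the $u$-line, and it is isomorphic to $\wt Y\times\G_m$ over $u\ne0$. Its fiber at $u=1$ is $\wt Y$, and its fiber at $u=0$ has $\wt Y_0$ as a component. The bundle $\cl M_b$ is defined on the whole family and is nef on every fiber. Hence
\[
\cl M_b^{\,n}\cdot\wt Y\geq\cl M_b^{\,n}\cdot\wt Y_0 ,
\]
where the right-hand side is computed on $\wt S_b\times\ol V^m$.

\textbf{Step 3.} Let $r_i$ be the dimension of the image of $Y_{i,0}$ in $V$, and put $r=\sum r_i$. Since all classes involved are nef,
\[
\cl M_b^{\,n}\cdot\wt Y_0\ \geq\ \Big(\prod_ia_i^{r_i}\Big)\ F_b^{\,n-r}\cdot D_1^{r_1}\cdots D_m^{r_m}\cdot\wt Y_0 .
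\]
Represent $D_i^{r_i}$ by a general linear subspace of $\ol V$. The resulting effective cycle on $\wt Y_0$ has a component of the form $\wt Z\times\{w\}$. Here $w=(w_i)_i$ is a general point of the image of $Y_0$ in $V^m$, and $Z=\prod Z_i$, where $Z_i\subset S$ is a component of the fiber of $Y_{i,0}$ over $w_i$. We have $\dim Z_i=\dim Y_i-r_i$, and $\delta|_Z$ is generically finite by Step 1. Proposition \ref{prop_hom} gives $F_b^{\,n-r}\cdot\wt Z\geq\prod a_i^{\dim Z_i}$, which completes the proof.
\end{proof}

\subsection{The height inequality}

\begin{prop}\label{prop_vojta}
Let $X\subset G$ be an irreducible subvariety of positive dimension. There is a constant $c$ with the following property. Let $x_1,\dots,x_m\in X\setminus\Sp(X)$ satisfy $h(x_i)\geq c$. Let $b_1,\dots,b_m$ be powers of $2$ with $b_i\geq c\,b_{i+1}$, and put $a_i=b_i^2$. Then
\begin{equation}\label{eq_vojta}
\frac1c\sum_ia_ih(x_i)\le\sum_{i<m}\Big(|b_ix_i-b_{i+1}x_{i+1}|_A^2+|a_ix_i-a_{i+1}x_{i+1}|_T\Big)+\sum_ia_ih_V(x_i).
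\end{equation}
\end{prop}

\begin{proof}
We construct a datum for Theorem \ref{thm_remond}. Implied constants do not depend on $x=(x_i)_i$ or on $b$.

Choose a very ample, projectively normal line bundle $\cl L$ on $\ol G$ such that the following bundles are globally generated: $\cl L-E$ for every $E\in\{E_j^0,E_j^\infty\}$, and $\cl L-\mu(2L+M)-D$ for $\mu=1,2$. Let $W$ be a finite family which spans $H^0(\ol G,\cl L)$ and contains a generating family $W_E$ of each subsheaf $\cl L(-E)$.

Let $\ol X$ be the closure of $X$ in $\ol G$, and let $\cl X$ be the closure of $X^m$ in $\wt G_b$. Thus $\cl X$ is the blow-up of $\ol X^m$ along $\cl I_b$. Put
\[
\kappa=2t(m-1)+1,\qquad\cl M=\cl M_b|_{\cl X},\qquad \cl P=\kappa\cl N_a-2\sum_{i,j}R_{ij}.
\]

\textbf{Step 1: The family $\Xi$.} The sheaf $\cl N_a(-U_{ij})$ is generated by the monomials of multidegree $a$ which involve only $W_{E_j^0}$ in the $i$-th factor and only $W_{E_j^\infty}$ in the next one. The analogous statement holds for $U'_{ij}$. Let $\Xi_{ij}$ be the union of these two sets of monomials. It generates $\cl I_{ij}\otimes\cl N_a$.

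Let $\Xi$ consist of all products of two elements of each $\Xi_{ij}$ with one arbitrary monomial of multidegree $a$. It defines a closed immersion of $\cl X$: the first factors embed the blow-up in a projective space over $\ol X^m$, and the last factor embeds $\ol X^m$.

The function $\log\max|W|_v-\log\max|W_E|_v$ is a local height for $E$. It therefore differs from the one in Construction \ref{constr_comp} by at most a bounded family. Let $\lambda_{ij,v}$ and $\lambda'_{ij,v}$ be the local heights of $x$ for $U_{ij}$ and $U'_{ij}$ formed from the positive and negative parts of $\ell_{j,v}$. Then
\begin{equation}\label{eq_Xi}
h_\PP(\Xi(x))=\kappa\sum_ia_ih_\PP(W(x_i))-2\sum_{i,j}\sum_v\min(\lambda_{ij,v},\lambda'_{ij,v})+O(|a|).
\end{equation}

\textbf{Step 2: The family $\Theta$.} Put $\mu_1=\mu_m=1$ and $\mu_i=2$ otherwise. The bundles $B_i=\kappa\cl L-\mu_i(2L+M)-D$ on $\ol G$ are globally generated, and we fix finite generating families for them. The theorem of the cube gives $(d_i^+)^*L+(d_i^-)^*L\cong2a_iL_i+2a_{i+1}L_{i+1}$, whence
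\[
\cl P-\cl M\cong\sum_{i<m}(d_i^+)^*L+\sum_ia_i\,\mathrm{pr}_i^*B_i .
\]
Let $(\theta_l)_l$ be a basis of $H^0(A,L)$. We take for $\Theta$ all products
\[
\prod_{i<m}(d_i^+)^*\theta_{l_i}\cdot\prod_i\mathrm{pr}_i^*\rho_i^{a_i},
\]
with $\rho_i$ in the generating family of $B_i$. They generate $\cl P-\cl M$, and their number does not depend on $b$.

Choose indices $l'_i$ with $\theta_{l'_i}(d_i^-(x))\neq0$, and let $\sigma_i$ be the canonical section of $\cl O(\mu_iM+D)$. Multiplication by
\[
\prod_{i<m}(d_i^-)^*\theta_{l'_i}\cdot\prod_i\mathrm{pr}_i^*\sigma_i^{a_i}
\]
embeds $\cl P-\cl M$ into $\kappa\cl N_a$. Let $U\subset X^m$ be the open set on which this section does not vanish. It contains $x$.

It remains to write the images of $\Theta$ as polynomials. We measure a polynomial at a finite place by the maximum, and at an infinite place by the sum, of the absolute values of its coefficients. These norms are submultiplicative. By projective normality, duplication on $A$ is given by quartic forms in the $\theta_l$, and each product $\theta_l(y+y')\theta_{l'}(y-y')$ is a form of bidegree $(2,2)$. By iteration, multiplication by $b_i$ is given by forms of degree $a_i$ and norm at most $\exp(c_va_i)$, for a bounded family $(c_v)$.

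Hence $\prod_i(d_i^+)^*\theta_{l_i}(d_i^-)^*\theta_{l'_i}$ is a polynomial of degree $2\mu_ia_i$ in the $i$-th copy of $(\theta_l)$, of norm at most $\exp(c_v|a|)$ after enlarging $(c_v)$. In the $i$-th copy, split each monomial into $a_i$ monomials of degree $2\mu_i$, and multiply each of these by $\rho_i\sigma_i$. The results belong to a fixed finite set of sections of $\kappa\cl L$, each of which is a form of degree $\kappa$ in $W$. So the images of $\Theta$ are polynomials of multidegree $\kappa a$ in $W$, and the family of their coefficients has height $O(|a|)$.

\textbf{Step 3: The heights.} The parallelogram law gives
\begin{align*}
h_\PP(\Theta(x))={}&\kappa\sum_ia_ih_\PP(W(x_i))-\sum_{i<m}|b_ix_i-b_{i+1}x_{i+1}|_A^2\\
&-\sum_ia_i\big(\mu_i|x_i|_T+h_V(x_i)\big)+O(|a|).
\end{align*}
Moreover,
\[
\sum_ia_i\mu_i|x_i|_T=\sum_{i,j}\sum_v(\lambda_{ij,v}+\lambda'_{ij,v}),\qquad \lambda_{ij,v}-\lambda'_{ij,v}=\ell_{j,v}(a_ix_i-a_{i+1}x_{i+1}).
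\]
Together with \eqref{eq_Xi} and the identity $\lambda+\lambda'-2\min(\lambda,\lambda')=|\lambda-\lambda'|$, this shows that $h_\PP(\Xi(x))-h_\PP(\Theta(x))$ equals the right-hand side of \eqref{eq_vojta} up to $O(|a|)$.

\textbf{Step 4: Conclusion.} An irreducible subvariety of $\ol X$ through $x_i$ is the closure of a subvariety $Y_i\subset X$. We have $x_i\notin\Sp(Y_i)$, because $\Sp(Y_i)\subset\Sp(X)$. So Proposition \ref{prop_int} verifies the hypothesis of Theorem \ref{thm_remond}. The ample heights $1+h$ and $1+h_\PP\circ W$ are bounded by constant multiples of each other. Finally, the term $O(|a|)$ is absorbed by the left-hand side once all $h(x_i)$ are large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_height}]
Suppose that the theorem fails. Then there are points $y_n\in X\setminus\Sp(X)$ with $\pi(y_n)\in\Lambda$ and $(1+h_V(y_n))/h(y_n)\to0$. In particular $h(y_n)\to\infty$. After passing to a subsequence, we may assume that $X$ is irreducible of positive dimension.

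Let $q_n$ be the power of $2$ with $q_n^2\le h(y_n)<4q_n^2$. In the finite-dimensional space $\Lambda\otimes\Q$, the sequence $\pi(y_n)/q_n$ is bounded for $|\cdot|_A$, and the sequence $\pi(y_n)/q_n^2$ is bounded for $|\cdot|_T$. We may assume that they are Cauchy sequences for these seminorms.

Let $\varepsilon>0$. Choose $n_1<\dots<n_m$ large and far apart, and put $x_i=y_{n_i}$, $q=q_{n_m}$ and $b_i=q/q_{n_i}$. Then Proposition \ref{prop_vojta} applies. Each of the $3m-2$ terms on the right of \eqref{eq_vojta} is at most $\varepsilon q^2$, while $a_ih(x_i)\geq q^2$ for all $i$. This is a contradiction for $\varepsilon<1/(3c)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm_finite}]
Put $|s|=|s|_A+|s|_T$. Since $L+M$ is ample, Northcott's theorem shows that $S$ has only finitely many points of bounded degree and bounded $|s|$.

(a) The group $\pi(\Gamma)$ is defined over a number field, so it has only finitely many elements with $|s|\le1$. By Minkowski's theorem, $|\cdot|$ is then a norm on $\pi(\Gamma)\otimes\R$. The minimum in the statement is the word length of $\pi(\gamma)$. It is therefore $O(1+|\pi(\gamma)|)$, and hence $O(1+h(\gamma))$. Now apply Theorem \ref{thm_height} and Lemma \ref{lem_log}.

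(b) If $\Gamma$ is finitely generated, then (a) gives $\|\gamma\|\le C\log(2+\|\gamma\|)$, and we are done. In general, choose a finitely generated subgroup $\Gamma_0$ such that $\Gamma/\Gamma_0$ is torsion. Let $K$ be a number field over which $G$, $X$ and the elements of $\Gamma_0$ are defined.

The group $\Gamma_K=\Gamma\cap G(K)$ embeds in $S(K)$. Each of its elements is congruent modulo $\Gamma_0$ to one of bounded seminorm. So $\Gamma_K/\Gamma_0$ is finite, and $\Gamma_K$ is finitely generated.

Let $\gamma\in\Gamma\cap(X\setminus\Sp(X))$. By Corollary \ref{cor_special}(b), it has degree at most $N$ over $K$. The differences $\sigma\gamma-\gamma$, for $\sigma\in\mathrm{Gal}(k/K)$, are thus torsion points of degree at most $N^2$. As $G_\tors$ embeds in $S$, they are killed by an integer $e\geq1$ which does not depend on $\gamma$. Hence $\gamma$ lies in $\{\gamma'\in\Gamma: e\gamma'\in\Gamma_K\}$. This group is finitely generated, and the first case applies.
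\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The subvariety $X'=X/H$ of $G/H$ has trivial stabilizer. By Corollary \ref{cor_special}(a), the set $X'\setminus\Sp(X')$ is open and dense in $X'$. So the image $\Gamma'$ of $\Gamma$ meets it in a dense subset. If $\Gamma'$ contains no non-zero unipotent element, this subset is finite by Theorem \ref{thm_finite}(b). Then $X'$ is a point.
\end{proof}

\section{Applications and examples}\label{sec_ex}

\subsection{Vector extensions of abelian varieties}
For many non-split extensions, the condition $\Gamma\cap V=0$ passes to all quotients. The Mordell--Lang conjecture then holds in its classical form.

\begin{cor}
Let $G$ be an extension of an abelian variety $A$ by a vector group $V$, and let $\Gamma\subset G$ be a subgroup of finite rank with $\Gamma\cap V=0$. Assume one of the following.
\begin{enumerate}[(i)]
\item $A$ is simple and $\Hom(G,\G_a)=0$.
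\item $G$ is the universal vector extension $E(A)$, and $\Gamma$ is stable under $\End(A)$.
\end{enumerate}
Then, for every subvariety $X\subset G$, the closure of $X\cap\Gamma$ is a finite union of translates of algebraic subgroups.
\end{cor}

\begin{proof}
We apply Theorem \ref{thm_main} to the components of the closure. Let $H$ be an algebraic subgroup and let $\gamma\in\Gamma\cap(H+V)$. We have to show that $\gamma\in H$. Since vector groups are torsion free, it suffices to show that a positive multiple of $\gamma$ lies in $H$. So we may assume that $H$ is connected. Put $B=\pi(H)$.

In case (i), if $B=0$ then $\gamma\in\Gamma\cap V=0$. If $B=A$, then $G/H$ is a vector group and hence zero.

In case (ii), choose $\varphi\in\End(A)$ whose kernel has identity component $B$. Then $\varphi(\gamma)\in\Gamma\cap V=0$. So a positive multiple of $\gamma$ lies in the identity component of the kernel of $\varphi$ on $E(A)$, which is the image of $E(B)$. This image lies in $H+V$. It maps to zero in the vector group $(H+V)/H$, because $\Hom(E(B),\G_a)=0$.
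\end{proof}

\subsection{Equations with polynomial coefficients}
The split case gives a Mordell--Lang theorem with moving targets, and an extension of Laurent's finiteness theorem from tori to semiabelian varieties.

\begin{cor}\label{cor_poly}
Let $S$ be a semiabelian variety and let $X\subset\A^r\times S$ be a subvariety. For $w\in\A^r$, let $X_w^\circ$ be the fiber $X_w\subset S$ with all the cosets of positive dimension that it contains removed.
\begin{enumerate}[(a)]
\item For every subgroup $\Lambda\subset S$ of finite rank there is a constant $C$ such that
\[
|s|_A^2+|s|_T\le C\,(1+h_\PP(1:w))
\]
for all $w\in\A^r$ and all $s\in\Lambda\cap X_w^\circ$.
\item If $P_1,\dots,P_r\in S$ are linearly independent over $\Z$, there are only finitely many $n\in\Z^r$ with $n_1P_1+\dots+n_rP_r\in X_n^\circ$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $G=\G_a^r\times S$. A connected subgroup not contained in $\G_a^r$ has infinite torsion, so it contains a non-zero semiabelian subvariety of $0\times S$. Hence the fibers of $X\setminus\Sp(X)$ are the sets $X_w^\circ$. Now (a) is Theorem \ref{thm_height}. Part (b) is Theorem \ref{thm_finite}(b) for $\Gamma=\{(n,\sum n_iP_i):n\in\Z^r\}$.
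\end{proof}

\begin{example}
Let $A\subset\PP^N$ be a simple abelian variety with independent points $P_1,\dots,P_r$. Let $f(n;x)$ be a polynomial in $n=(n_1,\dots,n_r)$ and in the coordinates $x$ of $\PP^N$, homogeneous in $x$. Then the equation
\[
f(n;\,n_1P_1+\dots+n_rP_r)=0
\]
has only finitely many solutions $n\in\Z^r$ for which $f(n;-)$ does not vanish identically on $A$.
\end{example}

\subsection{The role of unipotent elements}

\begin{example}\label{ex_log}
Let $G=\G_a\times\G_m$, $\Gamma=\Z\times2^\Z$ and $X=\{(w,z):w=z\}$. Then $\Sp(X)$ is empty, and $X$ contains the points $\gamma_n=(2^n,2^n)$ for $n\geq0$. For the obvious generators, $\|\gamma_n\|=2^n+n$, and $\gamma_n$ has distance $n$ from $\Gamma\cap V$. So the logarithm in Theorem \ref{thm_finite}(a) is optimal, and the hypothesis $\Gamma\cap V=0$ in (b) cannot be dropped.
\end{example}

\begin{example}
Let $G=\G_a^2\times\G_m^2$, let $\Gamma=\{(l,n,2^l,3^n):l,n\in\Z\}$, and let $X$ be the product of the parabola $w_2=w_1^2$ with $\G_m^2$. The sequences $l$, $2^l$ and $3^{l^2}$ are algebraically independent, as their growth shows. So $X\cap\Gamma$ is dense in $X$, although $\Gamma\cap V=0$ and $X$ is not a coset. This is why Theorem \ref{thm_main} passes to the quotient by the stabilizer.
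\end{example}

\appendix
\section{Homogeneity of intersection numbers}\label{app}
We keep the notation of Construction \ref{constr_bundle}. The following property goes back to Faltings \cite{Fal91} for abelian varieties and to Vojta \cite{Voj} in general, see also \cite{Rem03}. The first step of the proof given here is Tevelev's construction of tropical compactifications \cite{Tev}.

\begin{prop}\label{prop_hom}
Let $Z_1,\dots,Z_m\subset S$ be irreducible subvarieties. Put $Z=\prod Z_i$ and $n=\dim Z$, and let $I(b)=F_b^{\,n}\cdot\wt Z$, computed on $\wt S_b$. With $\mathbf 1=(1,\dots,1)$, we have
\[
I(b)=I(\mathbf 1)\prod_ia_i^{\dim Z_i}.
\]
If $\delta|_Z$ is generically finite, then $I(\mathbf 1)\geq1$.
\end{prop}

\begin{proof}
For $b=\mathbf 1$, the toric coordinates of $s_i-s_{i+1}$ have divisors $U_{ij}-U'_{ij}$, locally over $A^m$. Hence $\delta$ extends to a morphism $\wt S_{\mathbf 1}\to\ol S^{m-1}$, and $F_{\mathbf 1}$ is the pullback of the ample class $\sum_i(L+M)_i$. This proves the last assertion.

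\textbf{Step 1.} We refine the compactification. Let $\ol Z_i$ be the closure of $Z_i$ in $\ol S$. Embed $T$ in $(\PP^1)^t\times\Hilb(\ol S)^m$ by $z\mapsto(z,(z^{-1}\ol Z_i)_i)$. The normalization of the closure is a complete toric variety. Let $P$ be a smooth toric resolution of it, and put $S_P=S\times^TP$. The orbits of $T$ in $P$ stratify $S_P$. Let $Z_i'$ be the closure of $Z_i$ in $S_P$.

The preimage of $Z_i'$ under the $T$-torsor $S\times P\to S_P$ is the closure of $\{(s,z)\in S\times T:z\cdot s\in Z_i\}$. It is an open part of the pullback of the universal family, so it is flat over $P$. Consequently $Z_i'$ meets each stratum of codimension $c$ in codimension at least $c$. The same holds for $Z'=\prod Z'_i\subset S_P^m$.

\textbf{Step 2.} Let $\rho\colon S'_b\to S_P^m$ be the blow-up of the ideal generated by $\cl I_b$. By the projection formula, we may compute $I(b)$ on the strict transform of $Z'$ in $S'_b$. The map $\rho$ is induced by an equivariant birational morphism onto $P^m$. So its fibers over a stratum of codimension $c\geq1$ have dimension at most $c-1$.

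By Step 1, the part of $\rho^{-1}(Z')$ over the boundary has dimension less than $n$. Therefore the refined pullback of $[Z']$ from the smooth variety $S_P^m$ is the class of the strict transform. By \cite[\S8.1]{Ful},
\[
I(b)=\alpha_b\cdot[Z'],\qquad\text{where }\ \alpha_b=\rho_*\big(F_b^{\,n}\cap[S'_b]\big).
\]
We fix an embedding $k\subset\mathbb C$ and view $\alpha_b$ as a class in $H^{2n}(S_P^m,\Q)$.

\textbf{Step 3.} The $T$-torsor $S\to A$ is topologically trivial, as it comes from algebraically trivial line bundles. A continuous trivialization identifies $S_P^m$, $S'_b$, $\rho$ and $c_1(F_b)$ with the corresponding objects for the split group $A\times T$. So we may compute $\alpha_b$ in the split case.

Let $\psi_i$ be the endomorphism of $A\times P$ which is multiplication by $b_i$ on $A$ and extends $z\mapsto z^{a_i}$ on $T$. The product $\psi=\prod\psi_i$ is finite and flat. It pulls $\cl I_{\mathbf 1}$ back to $\cl I_b$ and $F_{\mathbf 1}$ back to $F_b$. Blowing up and proper pushforward commute with flat base change, so $\alpha_b=\psi^*\alpha_{\mathbf 1}$.

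The cohomology of $P$ is generated by the invariant divisors, which $\psi_i^*$ multiplies by $a_i=b_i^2$. Hence $\psi_i^*$ acts on $H^l(A\times P,\Q)$ as multiplication by $b_i^{\,l}$. The pairing with $[Z']$ involves only the K\"unneth component of multidegree $(2\dim Z_i)_i$. On this component, $\psi^*$ is multiplication by $\prod_ia_i^{\dim Z_i}$.
\end{proof}

\end{document}
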